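\documentclass[12pt,oneside,a4paper]{amsart}

\usepackage{amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\vep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{theorem}[Thm]{Theorem}
\newtheorem{lemma}[Thm]{Lemma}
\newtheorem{proposition}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Thm]{Remark}
\newtheorem{example}[Thm]{Example}
\newtheorem{definition}[Thm]{Definition}

\begin{document}
\sloppy
\title[Synthesable translation-invariant subspaces]
{Synthesable translation-invariant subspaces in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schwartz's theorem on spectral synthesis is false in $\RR^n$ for $n\ge2$.
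We prove that nilpotent convolution operators are the only obstruction.
This gives a necessary and sufficient condition for synthesis in an arbitrary
closed translation-invariant subspace of $C^\infty(\RR^n)$, and it shows that
minimal invariant subspaces are one-dimensional. The result comes from a
Nullstellensatz: in any H\"ormander algebra, a closed radical ideal is
determined by its zeros. We also characterize the systems of convolution
equations that have a nonzero solution, and we show that for discrete spectrum
a failure of synthesis always produces a continuous chain of subspaces.
\end{abstract}

\maketitle

\section{Introduction and main results}

By an {\it invariant subspace} we mean a closed linear subspace $L$ of
$C^\infty(\RR^n)$ that is stable under translations. Such subspaces are exactly
the solution spaces of systems of convolution equations $\mu*u=0$, where $\mu$
runs over a family of compactly supported distributions. The {\it spectrum} of $L$ is
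the set of $\lambda\in\CC^n$ with $e^{i\lambda\cdot x}\in L$. Let $L_0$ be the
closed span of the exponential monomials $P(x)e^{i\lambda\cdot x}$ in $L$, where $P$ is
a polynomial. One says that $L$ admits {\it spectral synthesis} if $L=L_0$.
L.~Schwartz \cite{Sch} proved that this is always so for $n=1$.

There are two natural ways to go beyond this theorem, and synthesis breaks down
in both. The first, opened by A.~Aleman and B.~Korenblum \cite{AK}, is to stay on
the line and require only invariance under differentiation; see
\cite{ABB,Abu,AB}. In that setting A.~Baranov and Yu.~Belov \cite{BB} found the
exact condition for a spectrum to be {\it synthesable}, that is, to determine the
subspace once its residual interval is given. They also showed that the subspaces
sharing these data form a chain.

The second way is the older one: keep the translations and increase the
dimension. Here synthesis is known for special systems. These include a single
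equation \cite{Mal}, systems of partial differential equations \cite{Ehr,Pal},
rotation-invariant systems \cite{BST}, slowly decreasing systems \cite{BT}, and
various differential-difference systems \cite{BTY,BY1,BY2}. For general systems
D.~I.~Gurevich showed that it fails in a strong sense.

\begin{theorem}\label{gur}
\textup(\cite{Gur}\textup) For $n\ge2$ there is a nonzero invariant subspace of
$C^\infty(\RR^n)$, defined by finitely many equations, whose spectrum is empty.
\end{theorem}

It follows that for $n\ge 2$ the exponential monomials never determine a proper
invariant subspace (Remark \ref{nosyn}). So no condition on the spectrum can
play the role that it has in \cite{BB}, and the questions have to be asked
differently:
\smallskip

{\it Which property of an invariant subspace is responsible for synthesis? When
does a system of convolution equations have a nonzero solution? What lies between
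$L_0$ and $L$ when these spaces differ?}
\smallskip

The standard general criterion for synthesis is its dual form: the annihilator
of $L$ should be determined by its local ideals (see \cite{KT,Sz}). We show that
synthesis is governed by an algebraic property of the action of convolutions on $L$.

\begin{definition}
An invariant subspace $L$ is {\it reduced} if, for every compactly supported
distribution $\mu$, the equality $\mu*\mu*L=\{0\}$ implies $\mu*L=\{0\}$.
\end{definition}

\begin{theorem}\label{main}
Let $L$ be an invariant subspace of $C^\infty(\RR^n)$.
\begin{enumerate}
\item[(i)] $L$ is the closed span of the exponentials $e^{i\lambda\cdot x}$ that it
contains if and only if $L$ is reduced.
\item[(ii)] $L$ admits spectral synthesis if and only if the equalities
$\mu*L_0=\{0\}$ and $\mu*\mu*L=\{0\}$ together imply $\mu*L=\{0\}$.
\item[(iii)] If $L$ is minimal among the nonzero invariant subspaces, then
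$\dim L=1$.
\end{enumerate}
\end{theorem}

The condition in (i) does not mention exponentials, and nothing is assumed about
the equations or their number. Thus Schwartz's theorem survives in every
dimension modulo nilpotents. Part (iii) has no soft explanation, since there are
operators on nuclear Fr\'echet spaces without nontrivial invariant subspaces \cite{Atz}.

We deduce Theorem \ref{main} from a statement about holomorphic functions.
Let $\Omega\subset\CC^n$ be a pseudoconvex domain and let $p\ge1$ be
plurisubharmonic on $\Omega$. Assume, for some $C$, that $\log(1+|z|)\le Cp(z)$ and
that, for each $a\in\Omega$, the ball $B(a,e^{-Cp(a)})$ lies in $\Omega$ and
$p\le Cp(a)$ on this ball. The {\it H\"ormander algebra} $A_p(\Omega)$ \cite{Hor1}
consists of the holomorphic functions with $|F|\le e^{kp}$ for some $k$. It carries the
inductive limit topology. An ideal $I$ is {\it radical} if $F^2\in I$ implies $F\in I$.

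\begin{theorem}\label{nss}
A closed radical ideal $I$ of $A_p(\Omega)$ contains every function of
$A_p(\Omega)$ that vanishes at the common zeros of $I$. In particular, every
proper closed prime ideal has a zero.
\end{theorem}

Without growth conditions this is part of O.~Forster's theory of Stein algebras
\cite{For}. For functions of polynomial growth in the disc, all closed ideals were
described by B.~Korenblum \cite{Kor}. We know of no earlier general result in
several variables, where the ideal sheaf no longer determines a closed ideal.

For the second question let $A=A_p(\CC^n)$ with
$p(z)=|{\rm Im}\,z|+\log(e+|z|)$. This is the algebra of Fourier transforms of
compactly supported distributions. Let $m$ be the normalized Lebesgue measure on the
unit ball. For a probability measure $\sigma$ on $\CC^n$ with
$\int p\,d\sigma<\infty$ put
$$
J_\sigma(F)=\int\log|F|\,d\sigma-\int\log|F|\,dm,\qquad F\in A\setminus\{0\}.
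$$
We also put $J_\sigma(0)=+\infty$, and $J_\sigma(I)=\inf_{G\in I}J_\sigma(G)$ for
an ideal $I$. We call $\sigma$ a {\it Jensen measure} if $J_\sigma\ge0$ on $A$.

\begin{theorem}\label{jen}
Let $I$ be an ideal of $A$.
\begin{enumerate}
\item[(i)] If $F\in\overline I$, then $J_\sigma(F)\ge J_\sigma(I)$ for all Jensen
measures $\sigma$. Conversely, if $F\in A$ satisfies these inequalities, then
$F^{n+2}\in\overline I$.
\item[(ii)] The system $\mu*u=0$, $\hat\mu\in I$, has a nonzero solution if and only
if $J_\sigma(I)>0$ for some Jensen measure $\sigma$.
\item[(iii)] If $\overline I\ne A$, then $\bigcap_{k}\overline{I^k}=\{0\}$.
\end{enumerate}
\end{theorem}

By Jensen's formula, a common zero produces a measure as in (ii). The remaining
measures detect an analogue of a common singular inner factor, so (ii) is a
counterpart of Beurling's theorem on outer functions. Part (iii) says that,
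for any nonzero invariant subspace $L$, the solutions of the iterated systems
$\mu_1*\dots*\mu_k*u=0$, where $\mu_j*L=\{0\}$, are together dense in
$C^\infty(\RR^n)$. When $L$ is the space of constants, this is the Weierstrass theorem.

Our last result corresponds to the chain theorem of \cite{BB}. In several
variables the subspaces with given exponential monomials are not totally ordered
(Example \ref{ex2}), but their maximal chains can be described.

\begin{theorem}\label{chain}
Let $L$ be an invariant subspace with discrete \textup(possibly empty\textup)
spectrum. If $L\ne L_0$, then every maximal chain of invariant subspaces between
$L_0$ and $L$ is order-isomorphic to $[0,1]$. In particular, $\dim L/L_0$ is
either $0$ or $\infty$.
\end{theorem}

Theorems \ref{main}, \ref{jen} and \ref{chain} also hold, with the same proofs, for
the closed differentiation-invariant subspaces of the space $H(\CC^n)$ of entire
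functions. There $\mu$ is an analytic functional and $p(z)=1+|z|$. We do not obtain
a parametrization of all invariant subspaces, and we do not know whether
discreteness is needed in Theorem \ref{chain}.

The proof of Theorem \ref{nss} rests on a dichotomy. If the ideal is not stable
under differentiation, we pass to a smooth hypersurface and lower the dimension.
If it is stable, we extract approximate $k$-th roots of one of its elements and
let $k\to\infty$. Several ingredients are borrowed. Alternating derivatives with
radicals recalls J.~J.~Kohn's algorithm \cite{Kohn}. Forcing a function to be small
by a singular weight goes back to E.~Bombieri \cite{Bom}. The cut-off in Lemma
\ref{key} is of Donnelly--Fefferman type \cite{DF}, and Lemma \ref{res} is a version
of the interpolation results of \cite{BT}. In Theorem \ref{jen}, the exponent comes
from the argument of Brian\c con and Skoda \cite{BS}, and the duality is that of
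D.~A.~Edwards \cite{Edw}, which B.~N.~Khabibullin \cite{Kha} developed for weighted
spaces of holomorphic functions.

Section \ref{tools} collects the tools. Theorems \ref{nss} and \ref{main} are proved
in Section \ref{pnss}, Theorem \ref{jen} in Section \ref{pjen}, and Theorem
\ref{chain} in Section \ref{pchain}. Section \ref{EX} contains examples.
\medskip
\\
{\bf Notations.} For a function or a family of functions $I$, the set of
common zeros is $\cZ(I)$. The ideal of functions vanishing on a set $Z$ is $\cI(Z)$.
We write $(I:I')=\{G: GI'\subset I\}$. For $f=(f_1,\dots,f_l)$, $|f|$ is the
Euclidean norm. The constant $C$ may change from line to line.

\section{Weighted Riemann domains}\label{tools}

Our induction on the dimension leads from domains in $\CC^n$ to their hypersurfaces,
so we work with a class of manifolds that contains both.

A {\it Stein Riemann domain} of dimension $d\ge0$ is a Stein manifold $X$, with at
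most countably many components, together with a local biholomorphism
$z:X\to\CC^d$. The map $z$ defines derivatives $\partial_1,\dots,\partial_d$ and a
volume $dV$, which is the counting measure if $d=0$. We say that the ball $B(a,r)$
exists if $z$ maps some neighborhood of $a$, denoted by $B(a,r)$, biholomorphically
onto the Euclidean ball with center $z(a)$ and radius $r$.

\begin{definition}
A {\it weighted Riemann domain} is a Stein Riemann domain $X$ with a
plurisubharmonic function $p\ge1$ such that, for some $C_0$,
\begin{enumerate}
\item[(W1)] the measure $d\nu=e^{-C_0p}dV$ is finite;
\item[(W2)] for each $a\in X$ the ball $B(a,e^{-C_0p(a)})$ exists, and
$p\le C_0p(a)$ on it.
\end{enumerate}
\end{definition}

Let $A(X)$ be the algebra of holomorphic functions with $|F|\le e^{kp}$ for some
$k$. A subset of $A(X)$ is {\it bounded} if one $k$ serves for all its elements. A
sequence {\it converges boundedly} if it is bounded and converges pointwise. An ideal
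is {\it b-closed} if it contains the limits of its boundedly convergent sequences.
By Montel's theorem, every bounded sequence has a boundedly convergent subsequence.

By (W1), (W2) and the mean value inequality, a family of holomorphic functions is
bounded in $A(X)$ if and only if it is bounded in $L^2(e^{-kp}dV)$ for some $k$. By
the Cauchy estimates, each derivative of a function $F\in A(X)$ is at most
$e^{Cp(a)}$ in modulus on $B(a,\frac12e^{-C_0p(a)})$, with $C$ independent of $a$.
In particular, $\partial_jA(X)\subset A(X)$.

A pair $(\Omega,p)$ as in Theorem \ref{nss} is a weighted Riemann domain. There $p$ is
an exhaustion function, so bounded convergence implies convergence in $A_p(\Omega)$.
Hence closed ideals are b-closed.

\subsection{Classical theory.}
We use three $L^2$ theorems. In each of them $X$ is a Stein Riemann domain of
dimension $d\ge1$, $\phi$ is a locally bounded plurisubharmonic function on $X$,
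and $c_d$ depends only on $d$. They are the usual statements on Stein manifolds,
with functions identified with $(d,0)$-forms by means of $dz_1\wedge\dots\wedge dz_d$.

\begin{theorem}[H\"ormander, Demailly; {\cite[Ch.~VIII, \S6]{Dem}}]\label{H}
Let $\psi$ be smooth and plurisubharmonic. Let $\alpha$ be a smooth
$\dbar$-closed $(0,1)$-form with
$i\bar\alpha\wedge\alpha\le\Theta\, i\partial\dbar\psi$, where $\Theta\ge0$ is a bounded
function. If the right-hand side below is finite, there is $v$ with $\dbar v=\alpha$ and
$$
\int_X|v|^2e^{-\phi-\psi}dV\le c_d\int_X\Theta e^{-\phi-\psi}dV .
$$
\end{theorem}

\begin{theorem}[Ohsawa, Takegoshi \cite{OT}]\label{OT}
Let $f$ be holomorphic on $X$, and let $\partial_1f\ne0$ on $Y=\cZ(f)$. Regard $Y$ as
a Riemann domain by means of $(z_2,\dots,z_d)$. For every holomorphic
$g\in L^2(Y,e^{-\phi}dV_Y)$ there is a holomorphic $F$ on $X$ such that
$F=g\,\partial_1f$ on $Y$ and
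$$
\int_X|F|^2(1+|f|^2)^{-2}e^{-\phi}dV\le c_d\int_Y|g|^2e^{-\phi}dV_Y .
$$
\end{theorem}

\begin{theorem}[Skoda \cite{Sk}; {\cite[Ch.~VIII, \S9]{Dem}}]\label{Sk}
Let $X$ be connected, let $f=(f_1,\dots,f_l)\not\equiv0$ and $F$ be holomorphic, and
let $s>1$, $q=\min(d,l-1)$. If $\int_X|F|^2|f|^{-2sq-2}e^{-\phi}dV<\infty$, then
$F=\sum f_jh_j$ with holomorphic $h_j$ such that
$\int_X|h|^2|f|^{-2sq}e^{-\phi}dV<\infty$.
\end{theorem}

Take $s=1+\frac1{2d}$. On a connected weighted Riemann domain we obtain, for
$f_j\in A(X)$, holomorphic $F$ and any $k \ge 0$, the implication
\begin{equation}\label{skoda}
\int_X|F|^2|f|^{-2d-3}e^{-kp}dV<\infty\quad\Longrightarrow\quad
F\in f_1A(X)+\dots+f_lA(X).
\end{equation}

\subsection{Duality.}\label{dual}
In this subsection $A=A_p(\CC^n)$ for one of the two weights
$|{\rm Im}\,z|+\log(e+|z|)$ and $1+|z|$. The transform
$\hat\mu(z)=\mu(e^{-iz\cdot x})$ identifies $A$ with the strong dual of
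$C^\infty(\RR^n)$ or of $H(\CC^n)$, respectively. We need the following standard facts.

First, the map $L\mapsto I(L)=\{\hat\mu:\mu*L=\{0\}\}$ is an order-reversing bijection
between invariant subspaces and closed ideals of $A$, and the spectrum of $L$ is
$\cZ(I(L))$. The exponential monomials in $L$ correspond to the functionals
$F\mapsto(P(\partial)F)(w)$ that vanish on $I(L)$. So, by linear algebra,
$F\in I(L_0)$ if and only if
\begin{equation}\label{jets}
\text{for all } w\in\CC^n,\ M\in\mathbb N\ \text{ there is }G\in I(L)\ \text{ with }\
F-G=O(|z-w|^M).
\end{equation}

Second, a sequence converges in $A$ if and only if it converges boundedly. By the
Krein--\v Smulian theorem, a sequentially closed linear subspace of $A$ is closed.

Third, for each continuous linear functional $\ell$ on $A$ there is a continuous
function $\rho\ge0$ such that $\rho/p\to\infty$ at infinity and
\begin{equation}\label{AU}
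|\ell(F)|\le C\sup_{\CC^n}|F|e^{-\rho},\qquad F\in A;
\end{equation}
see \cite[Ch.~V]{Ehr}.

\subsection{Localization and restriction.}
From now on in this section, $(X,p)$ is a weighted Riemann domain of dimension $d\ge1$.

\begin{lemma}\label{loc}
Let $I\subset A(X)$ be a b-closed radical ideal, and let $h\in A(X)\setminus I$,
$|h|\le e^{Kp}$. Then $X_h=\{h\ne0\}$ with the weight $q=(K+1)p-\log|h|$ is a weighted
Riemann domain, and
$$
I_h=\{F\in A(X_h):\ h^jF\in I|_{X_h}\ \text{for some } j\ge0\}
$$
is a proper b-closed radical ideal of $A(X_h)$ that contains $I|_{X_h}$.
\end{lemma}

\begin{proof}
The manifold $X_h$ is Stein, $q$ is plurisubharmonic on it, and $q\ge p$. This gives (W1).
Since $|h(a)|\ge e^{-q(a)}$, the Cauchy estimates show that $|h|\ge|h(a)|/2$ on
$B(a,e^{-Cq(a)})$ for large $C$. This gives (W2).

Let $F\in A(X_h)$, $|F|\le e^{kq}$, where $k\ge0$ is an integer. The function $h^{k+1}F$,
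extended by zero, is an element $\tilde F$ of $A(X)$ by Riemann's theorem. Therefore $I_h$ is an
ideal. If $F\in I_h$ or $F^2\in I_h$, then $h^j\tilde F^2\in I$ for some $j$. So a
power of $h\tilde F$ lies in $I$, and hence $h\tilde F\in I$. Conversely,
$h\tilde F\in I$ implies $F\in I_h$. Thus $I_h$ is radical and
$$
F\in I_h\iff h\tilde F\in I .
$$
For fixed $k$ the map $F\mapsto h\tilde F$ preserves bounded convergence, so $I_h$ is
b-closed. Taking $F=1$ and $k=0$, we see that $1\in I_h$ would give $h^2\in I$, which
is false.
\end{proof}

\begin{lemma}\label{res}
Let $f\in A(X)$ satisfy $|\partial_1f|\ge e^{-Cp}$ on $X$, and let $Y=\cZ(f)$.
\begin{enumerate}
\item[(a)] If $F\in A(X)$ vanishes on $Y$, then $F/f\in A(X)$.
\item[(b)] If $Y\ne\emptyset$, then $Y$, with the map $z'=(z_2,\dots,z_d)$ and the weight
$p|_Y$, is a weighted Riemann domain. Every bounded subset of $A(Y)$ is the restriction
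of a bounded subset of $A(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $K$ so large that, for every $a\in X$, the number $M=e^{Kp(a)}$ has the
following properties. We have $M\ge8$ and $|\partial_1f(a)|\ge1/M$. The ball
$B(a,1/M)$ exists, and on it $p\le Kp(a)$, $|df|\le M$ and $|d\partial_1f|\le M$.

Put $r=r(a)=M^{-3}$. On $B(a,4r)$ we have
$|\partial_1f-\partial_1f(a)|\le|\partial_1f(a)|/2$. Hence
\begin{equation}\label{inj}
|f(b)-f(b')|\ge\frac{|z_1(b)-z_1(b')|}{2M},\qquad b,b'\in B(a,4r),\quad z'(b)=z'(b').
\end{equation}
Let $\Delta_a$ be the open disc of radius $r$ centered at $a$ in the $z_1$-direction.

(a) The function $F/f$ is holomorphic. Either $|f(a)|\ge r/(4M)$ or, by \eqref{inj},
$|f|\ge r/(4M)$ on $\partial\Delta_a$. In both cases $|(F/f)(a)|\le e^{Cp(a)}$; in the
second case we use the maximum principle.

(b) As a closed submanifold of $X$, $Y$ is Stein. Let $a\in Y$ and
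$|z'-z'(a)|<r/(4M^2)$. By \eqref{inj} and Rouch\'e's theorem, $f(\cdot,z')$ has
exactly one zero in the disc $|z_1-z_1(a)|<r$. These zeros form a ball in $Y$, which
proves (W2).

The discs $\Delta_a$, $a\in Y$, are pairwise disjoint. Indeed, if $\Delta_a$ meets
$\Delta_b$ and $r(b)\le r(a)$, then $b\in B(a,4r(a))$ and $z'(b)=z'(a)$, so $a=b$ by
\eqref{inj}. The natural map of $\{(a,w)\in Y\times\CC:|w|<r(a)\}$ onto the union of
these discs has Jacobian $1$. Therefore
$$
\pi\int_Yr(a)^2e^{-C_0Kp(a)}dV_Y(a)\le\int_Xe^{-C_0p}dV<\infty ,
$$
which proves (W1). To extend the functions $g$ of a bounded subset of $A(Y)$, apply
Theorem \ref{OT} to $g/\partial_1f$ with $\phi=kp$ and $k$ large.
\end{proof}

\subsection{Key lemma.}
The next lemma produces a holomorphic function that is close to $1$ and is small
where a given function $t$ is small.

\begin{lemma}\label{key}
Let $\Sigma\subset X$ be the zero set of a holomorphic function and have measure zero.
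Let $t>0$ be a function on $X\setminus\Sigma$ such that $\log t$ is pluriharmonic, and let
$0<\vep<1$. Then there is a holomorphic function $H$ on $X\setminus\Sigma$ with
$$
\int\frac{|H|^2\,d\nu}{t^{1-\vep}(1+t)^{\vep}}<\infty,\qquad
\int\frac{|H-1|^2}{1+t}\,d\nu\le C\,\nu\big(\{t\le1/2\}\big),
$$
where $C$ depends only on $d$ and $\vep$.
\end{lemma}

\begin{proof}
Fix a smooth function $\chi:\RR\to[0,1]$ that equals $0$ on $(-\infty,1/4]$ and $1$ on
$[1/2,\infty)$. On the Stein manifold $X\setminus\Sigma$ put
$$
\phi=(1-\vep)\log t+C_0p,\qquad \psi=\vep\log(1+t),\qquad
\alpha=\dbar\chi(t)=t\chi'(t)\,\dbar\log t .
$$
Since $\log t$ is pluriharmonic, $\phi$ is plurisubharmonic and
$$
i\partial\dbar\psi=\frac{\vep t}{(1+t)^2}\,i\,\partial\log t\wedge\dbar\log t .
$$
So Theorem \ref{H} applies with $\Theta=\vep^{-1}t(1+t)^2\chi'(t)^2$. This function is
bounded and vanishes unless $1/4\le t\le1/2$. We obtain $v$ with $\dbar v=\alpha$ and
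$$
\int\frac{|v|^2\,d\nu}{t^{1-\vep}(1+t)^\vep}\le C\,\nu\big(\{t\le1/2\}\big).
$$
The function $H=\chi(t)-v$ is holomorphic. The first estimate holds because $\nu$ is
finite and $\chi(t)=0$ for $t\le1/4$. The second holds because
$t^{1-\vep}(1+t)^\vep\le1+t$ and $\chi(t)=1$ for $t\ge1/2$.
\end{proof}

\section{Proof of Theorems \ref{nss} and \ref{main}}\label{pnss}

\subsection{Ideals stable under differentiation.}

\begin{proposition}\label{diff}
Let $X$ be a connected weighted Riemann domain, and let $I\ne\{0\}$ be a b-closed
radical ideal of $A(X)$ such that $\partial_jI\subset I$ for all $j$. Then $I=A(X)$.
\end{proposition}

\begin{proof}
For $d=0$ the algebra is $\CC$, so let $d\ge1$. Fix $g\in I\setminus\{0\}$.
\medskip

{\bf Step 1: Approximate roots.} For $k\ge1$ apply Lemma \ref{key} with
$\Sigma=\cZ(g)$, $t=|g|^{4/k}$ and $\vep=1/2$. Note that $1+t\le2+|g|^4\le e^{Cp}$. We
get functions $H_k$ such that, with $C$ independent of $k$,
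\begin{equation}\label{root}
\int_X|H_k|^2|g|^{-2/k}e^{-Cp}dV<\infty,\qquad
\int_X|H_k-1|^2e^{-Cp}dV\le C\,\nu\big(\{|g|\le2^{-k/4}\}\big).
\end{equation}
Being locally square integrable, $H_k$ extends holomorphically across $\cZ(g)$. The
right-hand side of the second inequality tends to $\nu(\cZ(g))=0$. Hence
$H_k\in A(X)$ and $H_k\to1$ boundedly.
\medskip

{\bf Step 2: The roots belong to $I$.} Fix $k$; the constants may now depend on it.
Put $N=2dk$, and let $f$ be the vector of all derivatives $\partial^\beta g$ with
$|\beta|\le N$. Its entries lie in $I$. We claim that
\begin{equation}\label{point}
|H_k(a)|^{2}\le e^{Cp(a)}|f(a)|^{1/k}
\end{equation}
whenever $f(a)\ne0$. If $|f(a)|\ge1$, this holds because $H_k\in A(X)$. Otherwise put
$$
r=\tfrac12e^{-C_0p(a)}|f(a)|^{1/N}.
$$
By Taylor's formula and the Cauchy estimates, on $B(a,r)$ we have
$$
|g|\le C|f(a)|+e^{Cp(a)}r^{N+1}\le e^{C'p(a)}|f(a)| .
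$$
The mean value inequality, (W2) and the first estimate in \eqref{root} now give
$$
|H_k(a)|^2\le Cr^{-2d}\int_{B(a,r)}|H_k|^2dV\le e^{Cp(a)}|f(a)|^{-2d/N}|f(a)|^{2/k}.
$$
Since $2d/N=1/k$, this is \eqref{point}.

By \eqref{point}, the function $F=H_k^{2k(d+2)}$ satisfies $|F|\le e^{Cp}|f|^{d+2}$
almost everywhere. So $F\in I$ by \eqref{skoda}. The ideal is radical, and therefore
$H_k\in I$. It is also b-closed, so $1\in I$ by Step 1.
\end{proof}

\subsection{Existence of a zero.}

\begin{proposition}\label{zero}
On a weighted Riemann domain $X$, every proper b-closed radical ideal $I$ of $A(X)$ has
a zero.
\end{proposition}

\begin{proof}
We use induction on $d=\dim X$ and distinguish two cases. For $d=0$ only the first occurs.

Suppose that $\partial_jI\subset I$ for all $j$, and assume that $I$ has no zeros. Let
$X_1,X_2,\dots$ be the components of $X$. The functions in $A(X_l)$ whose extensions
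by zero belong to $I$ form a b-closed radical ideal, stable under differentiation.
It is nonzero, since $I$ has no zeros. By Proposition \ref{diff}, the characteristic
function of $X_l$ lies in $I$. The partial sums of these characteristic functions
converge boundedly to $1$. So $1\in I$, a contradiction.

Now suppose that, after renumbering the coordinates, there is $f\in I$ with
$h=\partial_1f\notin I$. Pass to $(X_h,q)$ and $I_h$ as in Lemma \ref{loc}. We have
$f\in I_h$ and $|\partial_1f|\ge e^{-q}$ on $X_h$, so Lemma \ref{res} applies to
$Y=\cZ(f)\cap X_h$. By part (a) of that lemma, each function of $A(X_h)$ that vanishes
on $Y$ belongs to $I_h$. As $1\notin I_h$, it follows that $Y\ne\emptyset$. It also follows
that, for $F\in A(X_h)$,
\begin{equation}\label{iff}
F\in I_h\iff F|_Y\in I':=I_h|_Y .
\end{equation}
By part (b), restriction maps $A(X_h)$ onto $A(Y)$. Together with \eqref{iff}, this
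shows that $I'$ is a proper radical ideal of $A(Y)$.

The ideal $I'$ is b-closed. Indeed, let $g_l\in I'$ converge boundedly to $g$. Extend
the $g_l$ to a bounded sequence in $A(X_h)$. This sequence lies in $I_h$ by \eqref{iff},
and a subsequence converges boundedly to some $F\in I_h$. Then $g=F|_Y\in I'$.

Since $\dim Y=d-1$, the ideal $I'$ has a zero in $Y$. This point is a zero of $I$,
because $I|_Y\subset I'$.
\end{proof}

\subsection{End of the proof of Theorem \ref{nss}.}
Let $I$ be a closed radical ideal of $A_p(\Omega)$, and let $h\in A_p(\Omega)\setminus I$.
By Lemma \ref{loc} and Proposition \ref{zero}, the ideal $I_h$ has a zero in
$\{h\ne0\}$. This is a zero of $I$ at which $h$ does not vanish. Hence
$I=\cI(\cZ(I))$. \qed

\subsection{Proof of Theorem \ref{main}.}
Put $I=I(L)$ and $I_0=I(L_0)$, so that $I\subset I_0\subset\cI(\cZ(I))$.

(i) The subspace $L$ is reduced if and only if $I$ is radical. The closed span of the
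exponentials in $L$ corresponds to the ideal $\cI(\cZ(I))$, which is radical. So (i)
is Theorem \ref{nss} for the algebra $A$.

(ii) Necessity is obvious. Conversely, assume that $G\in I_0$ and $G^2\in I$ imply
$G\in I$. Let $F\in I_0$, and consider the closed ideal $I'=(I:F)\supset I$. If
$G^2F\in I$, then $GF\in I_0$ and $(GF)^2\in I$, whence $GF\in I$. Thus $I'$ is radical.
The function $F$ vanishes on $\cZ(I)\supset\cZ(I')$, so $F\in I'$ by Theorem \ref{nss}.
This means that $F^2\in I$, and therefore $F\in I$. We have shown that $I_0=I$.

(iii) If $L$ is minimal, then $I$ is maximal among the proper closed ideals. For
$F\notin I$ the ideal $(I:F)$ is proper, closed and contains $I$, so it equals $I$.
Hence $I$ is prime and has a zero $\lambda$. Then $L$ contains the invariant subspace
$\CC e^{i\lambda\cdot x}$ and so coincides with it. \qed

\section{Proof of Theorem \ref{jen}}\label{pjen}

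\subsection{Passing to the closure.}

\begin{lemma}\label{usc}
For each Jensen measure $\sigma$ and each ideal $I$ we have
$J_\sigma(\overline I)=J_\sigma(I)$.
\end{lemma}

\begin{proof}
Let $F_j\to F\ne0$ in $A$. Then $\log|F_j|\to\log|F|$ in $L^1_{\rm loc}$, and
$\log|F_j|\le Cp$. By Fatou's lemma, $J_\sigma(F)\ge\limsup J_\sigma(F_j)$. So the set
$S=\{F\in\overline I:J_\sigma(F)\ge J_\sigma(I)\}$ is sequentially closed. By Zorn's
lemma, choose a maximal linear subspace $V$ with $I\subset V\subset S$. The limits of
sequences from $V$ form a linear subspace contained in $S$, so they lie in $V$. Thus
$V$ is closed (Subsection \ref{dual}), and $V=\overline I$.
\end{proof}

\subsection{Construction of a Jensen measure.}

\begin{proposition}\label{sep}
Let $I\ne\{0\}$ be an ideal of $A$, and let $F\in A$ satisfy $F^{n+2}\notin\overline I$.
Then there are a Jensen measure $\sigma$ and $\delta>0$ such that
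\begin{equation}\label{gap}
J_\sigma(G)\ge k\,\big(J_\sigma(F)+\delta\big),\qquad G\in I^k,\quad k\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
Put $K=n+2$. Choose a continuous functional $\ell$ with $\ell|_I=0$ and
$\ell(F^K)\ne0$, and let $\rho$ be as in \eqref{AU}. Define
$$
\rho_0(z)=\frac1{2K}\min_{|\zeta-z|\le1}\rho(\zeta),\qquad
\omega_j=\max(\log|F|,\ \rho_0-j),\quad j\ge0 .
$$
Each $\omega_j$ is continuous and real-valued, and $\omega_j/p\to\infty$ at infinity.
Also $\omega_j\downarrow\log|F|$ as $j\to\infty$.

Let $\cU$ be the convex hull of the functions $\frac1k\log|G|$, where
$G\in I^k\setminus\{0\}$ and $k\ge1$. This set is stable under adding constants. Each
$u\in\cU$ is pluriharmonic outside the zero set of a nonzero entire function, and
satisfies $e^u\le C|f|$ for some finite vector $f$ with entries in $I$.

In Steps 1 and 2 we show that for some $j\ge1$ there is no $u\in\cU$ with
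\begin{equation}\label{uj}
u\le\omega_j,\qquad \int u\,dm\ge\int\log|F|\,dm-\frac1j .
\end{equation}
Assume, on the contrary, that such a function $u_j$ exists for every $j$.
\medskip

{\bf Step 1: Convergence of the weights.} The functions $u_j$ are locally uniformly
bounded above, and their integrals against $m$ are bounded below. So a subsequence,
still denoted by $u_j$, converges in $L^1_{\rm loc}$ to a plurisubharmonic function $u$.
By \eqref{uj}, $u\le\log|F|$, with equality on the unit ball. The function
$u-\log|F|$ is plurisubharmonic on the connected set $\CC^n\setminus\cZ(F)$ and attains
its maximum there. Hence $u=\log|F|$. It follows that
$$
t_j:=e^{2Ku_j}|F|^{-2K}\to1\quad\text{in measure with respect to }\nu ,
$$
and so $\eta_j:=\nu(\{t_j\le1/2\})\to0$.
\medskip

{\bf Step 2: Approximation of $F^K$.} Apply Lemma \ref{key} to $t_j$ with
$\vep=1/(2K)$. Let $H_j$ be the resulting function, and put $\Phi_j=F^KH_j$. Since
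$2K(1-\vep)=2n+3$, the two estimates of the lemma become
\begin{equation}\label{two}
\int\frac{|\Phi_j|^2\,d\nu}{e^{(2n+3)u_j}\big(|F|^{2K}+e^{2Ku_j}\big)^{\vep}}<\infty,
\qquad
\int\frac{|\Phi_j-F^K|^2}{|F|^{2K}+e^{2Ku_j}}\,d\nu\le C\eta_j .
\end{equation}
The second denominator is at most $2e^{2K\omega_0}$. So $\Phi_j$ is locally square
integrable and extends to an entire function. We have $e^{u_j}\le C|f|$ for a vector
$f$ with entries in $I$, depending on $j$. Hence the first estimate and \eqref{skoda}
give $\Phi_j\in I$. By the second estimate, the mean value inequality and the
choice of $\rho_0$,
$$
|\Phi_j(z)-F^K(z)|\le C\sqrt{\eta_j}\,\sup_{B(z,1)}e^{K\omega_0+C_0p/2}
\le C\sqrt{\eta_j}\,e^{\rho(z)} ,
$$
with $C$ independent of $j$ and $z$. By \eqref{AU}, $\ell(F^K)=\lim\ell(\Phi_j)=0$, a
contradiction.
\medskip

{\bf Step 3: Separation.} Fix $j$ for which \eqref{uj} has no solution in $\cU$. Put
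$\omega=\omega_j$, $\delta=1/j$ and $c=\delta-\int\log|F|\,dm$. For $u\in\cU$, the
function $u-\sup(u-\omega)$ lies in $\cU$ and is majorized by $\omega$. So it violates
the second inequality in \eqref{uj}. In other words, each of the functions
$$
\gamma_u=u-\omega-c-\int u\,dm,\qquad u\in\cU,
$$
has a positive supremum.

Regard $\gamma_u$ as a continuous map of the compact space $\CC^n\cup\{\infty\}$ to
$[-\infty,\infty)$, with $\gamma_u(\infty)=-\infty$. The real-valued continuous functions
that majorize some $\gamma_u$ form a convex set. It is disjoint from the open cone of
strictly negative functions. By the Hahn--Banach theorem, some probability measure
$\sigma$ on $\CC^n\cup\{\infty\}$ has nonnegative integrals on this set. By monotone
convergence,
\begin{equation}\label{gam}
\int\gamma_u\,d\sigma\ge0,\qquad u\in\cU .
\end{equation}

Fix one $u\in\cU$. Since $u\le Cp$ and $\omega/p\to\infty$, we have
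$\gamma_u\le C'-|\omega|/2$. So \eqref{gam} shows that $\sigma(\{\infty\})=0$ and that
$\omega$ and $p$ are $\sigma$-integrable. Taking $u=\frac1k\log|G|$ in \eqref{gam} and
using $\omega\ge\log|F|$, we get
$$
\frac1kJ_\sigma(G)\ge\int\omega\,d\sigma+c\ge J_\sigma(F)+\delta,\qquad G\in I^k .
$$
This is \eqref{gap}.

Finally, let $G\in I$ and $G_1\in A$ be nonzero. The numbers
$J_\sigma(GG_1^l)=J_\sigma(G)+lJ_\sigma(G_1)$, $l\ge1$, are bounded below by the finite
constant $\int\omega\,d\sigma+c$. Hence $J_\sigma(G_1)\ge0$, and $\sigma$ is a Jensen
measure.
\end{proof}

\subsection{End of the proof.}
If $I=\{0\}$, all the assertions are obvious, since $m$ is a Jensen measure. Let
$I\ne\{0\}$. Part (i) follows from Lemma \ref{usc} and from Proposition \ref{sep} with
$k=1$. The system in (ii) has a nonzero solution if and only if $1\notin\overline I$.
Since $J_\sigma(1)=0$, part (ii) is the case $F=1$ of (i). For (iii), apply
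Proposition \ref{sep} to $F=1$. By Lemma \ref{usc}, $J_\sigma\ge k\delta$ on
$\overline{I^k}$, whereas $J_\sigma(G)<\infty$ for every $G\ne0$. \qed

\section{Proof of Theorem \ref{chain}}\label{pchain}

Put $I=I(L)$ and $I_0=I(L_0)$.

\begin{lemma}\label{cond}
If $\cZ(I)$ is discrete, then the ideal $(I:I_0)$ has no zeros.
\end{lemma}

\begin{proof}
Since $I\subset(I:I_0)$, it is enough to consider a point $w\in\cZ(I)$. Locally, the
zero set of $I$ is the zero set of finitely many of its elements. So there are a vector
$f$ with entries in $I$ and a closed ball $B$ centered at $w$ in which $w$ is the only
zero of $f$. Let $c=\frac12\min_{\partial B}|f|$. The function $\phi$ that equals
$\log\max(|f|,c)$ in $B$ and $\log|f|$ outside $B$ is plurisubharmonic, and it is bounded
near $w$. By the H\"ormander--Bombieri theorem \cite[Theorem 4.4.4]{Hor2}, there is an
entire function $E$ with $E(w)=1$ and
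$$
\int|E|^2e^{-(2n+3)\phi}(1+|z|^2)^{-3n}dV<\infty .
$$
In particular, $E\in A$.

By the local Nullstellensatz, there is $M$ such that $|z-w|^{2M}|f|^{-2n-3}$ is bounded
on $B$. Given $F\in I_0$, use \eqref{jets} to find $G\in I$ with $F-G=O(|z-w|^M)$. Then
$E(F-G)\in I$ by \eqref{skoda}. Hence $EF\in I$, and so $E\in(I:I_0)$.
\end{proof}

Let $I\subset I_2\subsetneq I_1\subset I_0$ be closed ideals. We show that there is a
closed ideal strictly between $I_2$ and $I_1$. The ideal $(I_2:I_1)$ is proper and
closed. It contains $(I:I_0)$, so it has no zeros by Lemma \ref{cond}. By Theorem
\ref{nss} it is not radical. Thus there is $F\in A$ with $FI_1\not\subset I_2$ and
$F^2I_1\subset I_2$. Put $I_3=\overline{I_2+FI_1}$. Then $I_2\subsetneq I_3\subset I_1$.
Moreover, $I_3\ne I_1$, because $FI_3\subset I_2$.

Now let $\mathcal C$ be a maximal chain of invariant subspaces between $L_0$ and $L$.
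By maximality, $\mathcal C$ contains the intersection and the closed span of each of its
nonempty subfamilies, so it is complete as an ordered set. By the previous paragraph
it has no jumps. Let $(u_j)$ be a dense sequence in $C^\infty(\RR^n)$, and fix a bounded
metric defining the topology. The map $N\mapsto\sum_j2^{-j}\dist(u_j,N)$ is strictly
decreasing on $\mathcal C$. A chain without jumps that embeds in $\RR$ has a
countable order-dense subset. By Cantor's characterization of the order of the
line, $\mathcal C$ is isomorphic to $[0,1]$. \qed

\section{Examples}\label{EX}

The first example is a counterexample of Gurevich's type in which the nilpotents can be
written down. It shows that $\overline I$ need not be determined by its zeros,
even up to any fixed power. We work in $H(\CC^2)$, so $p=1+|z|$. Since $H(\CC^2)$ is an
invariant subspace of $C^\infty(\RR^4)$, this is also an example in the smooth setting.

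\begin{example}\label{ex1}
Put $g(t)=t(e^{-t}+e^{it})$ and $f(z)=z_2-g(z_1)$. There is $F_1\in A$ such that the
ideal $I=fA+F_1A$ has no zeros and is not dense. The function $1$ is a limit of
elements of the radical of $I$, but for no fixed $N$ is it a limit of functions $F$
with $F^N\in I$.
\end{example}

\begin{proof}
We have $\partial_2f=1$, so Lemma \ref{res} applies to the curve $Y=\{(t,g(t))\}$. On
$Y$ the weight is comparable to $1+|t|+|g(t)|$. Write $t=x+iy$ and let
$S_s(t)=e^{ist^2}$, $0\le s\le1$, so that $|S_s|=e^{-2sxy}$.

If $x<0<y$, then $|g(t)|\ge|t|(e^{|x|}-1)\ge|xy|$. In the same way, $|g(t)|\ge|xy|$ if
$y<0<x$. Hence the functions $S_s$ form a bounded subset of $A(Y)$, and they extend to a
bounded family $F_s\in A$. Clearly $f$ and $F_1$ have no common zeros.

In the quadrant $Q=\{x\ge0,\ y\ge0\}$ we have $|g(t)|\le2|t|$. Therefore
$$
I_s=\big\{F\in A:\ |F(t,g(t))|\le Ce^{C|t|-2sxy}\ \text{on } Q\ \text{for some } C\big\}
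$$
is an ideal. Let $F\in I_s$ and $|F|\le e^{kp}$. The function $F(t,g(t))/S_s(t)$ is of
exponential type in $Q$, and $|S_s|=1$ on $\partial Q$. By the Phragm\'en--Lindel\"of
principle,
$$
|F(t,g(t))|\le e^{k+3k(x+y)-2sxy},\qquad t\in Q .
$$
This bound depends only on $k$, so $I_s$ is closed. Considering the diagonal of $Q$, we
see that $F_s\in I_s\setminus I_{s'}$ for $s<s'$. Thus the ideals $I_s$ decrease strictly
from $I_0=A$. Since $I\subset I_1$, the ideal $I$ is not dense.

By Lemma \ref{res}(a), $F_{1/k}^k-F_1\in fA$, so $F_{1/k}$ lies in the radical of $I$. A
subsequence of $(F_{1/k})$ converges to a function equal to $1$ on $Y$, that is, to
$1+fG$ with $G\in A$. So $1$ is a limit of the elements $F_{1/k}-fG$ of the radical. On
the other hand, $F^N\in I$ implies that $F$ lies in the proper closed ideal $I_{1/N}$.
\end{proof}

\begin{example}\label{ex2}
Let $N$ be the invariant subspace with $I(N)=I_1$, and put $N'=e^{ix_2}N$. Both are
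nonzero and have empty spectrum. The ideal $I(N)$ contains $f$, while $I(N')$ contains
$f(z_1,z_2-1)=f-1$. Hence $N\cap N'=\{0\}$, and the ordering theorem of \cite{BB} has no
literal analogue in several variables.
\end{example}

\begin{remark}\label{nosyn}
Let $n\ge2$. Every proper invariant subspace $L$ of $C^\infty(\RR^n)$ is contained in a
strictly larger one with the same exponential monomials. Indeed, let $N$ be the
subspace from Theorem \ref{gur}. The spaces $e^{i\xi\cdot x}N$, $\xi\in\RR^n$, span a
nonzero closed translation-invariant ideal of the algebra $C^\infty(\RR^n)$ under
pointwise multiplication. Such an ideal is the whole algebra. So, after replacing $N$
by one of these spaces, we may assume that $N\not\subset L$. The ideal of
$\overline{L+N}$ lies between $I(L)I(N)$ and $I(L)$. Since $I(N)$ has no zeros, these two
ideals have the same jets at every point. By Subsection \ref{dual}, the subspaces
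$\overline{L+N}$ and $L$ contain the same exponential monomials.
\end{remark}

\end{document}
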